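\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\mF}{\mathcal F}
\newcommand{\mC}{\mathcal C}
\newcommand{\mH}{\mathcal H}
\newcommand{\mB}{\mathcal B}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We consider the Dirichlet or Neumann Laplacian on a polyhedral cone in $\R^n$, with no restriction on the dimension, on convexity or on the angles. We prove that the wave operators comparing it with the free Laplacian are bounded on $L^p$ for all $1<p<\infty$. The faces have to be flat: one curved piece of boundary makes the Dirichlet wave operators unbounded for every $p\ne2$. We further show that the wave group of any bounded polyhedron factors through the free wave group by $L^p$ bounded operators. Consequently the spectral cluster, Strichartz, fixed time and local smoothing estimates hold on every bounded polyhedron with no loss caused by the boundary.
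\end{abstract}

\title[W ave operators for polyhedral domains]{The $L^p$-continuity of wave operators for polyhedral domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study the Schr\"odinger equation in a region with reflecting walls,
$$
i\psi_t=-\Delta\psi,\qquad x\in K\subset\R^n,
$$
where $K$ is a nonempty open cone. Let $H$ be the Dirichlet or the Neumann Laplacian on $K$, that is, the operator associated with the form $\int|\nabla u|^2$ on $H^1_0(K)$ or on $H^1(K)$. Let $H_0=-\Delta$ on $\R^n$, and let $\one_K$ denote restriction to $K$. Our subject is the action on $L^p$ of the wave operators
$$
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}\one_Ke^{-itH_0}.
$$

An open set is called \emph{polyhedral} if it is obtained from finitely many half-spaces by unions, intersections and complements. It need not be convex or Lipschitz, and it may have slits. Throughout, $D=-i\nabla$, $\la\lambda\ra=(1+|\lambda|^2)^{1/2}$, and $\les$ is an inequality up to a constant factor. Unless stated otherwise, each result holds for both boundary conditions. Our main theorem is the following.

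\begin{theorem}\label{thm:main}
Let $K\subset\R^n$, $n\ge1$, be a polyhedral cone. Then $W_\pm$ exist and extend to bounded operators from $L^p(\R^n)$ to $L^p(K)$ for all $1<p<\infty$.
\end{theorem}

Thus edges and vertices of any kind are harmless. Curvature, on the other hand, destroys every bound except the one on $L^2$.

\begin{theorem}\label{thm:curved}
Let $K\subset\R^n$, $n\ge3$, be any open cone, with the Dirichlet condition. Suppose that near some point of $\partial K\setminus\{0\}$ the cone is one side of a smooth hypersurface whose second fundamental form at that point is not zero. Then $W_\pm$ are unbounded on $L^p$ for every $p\neq2$.
\end{theorem}

A bounded domain has discrete spectrum, so its Laplacian is not equivalent to a part of $H_0$. For polyhedra there is nevertheless a substitute for the wave operators.

\begin{theorem}\label{thm:bdd}
Let $H$ be the Laplacian on a bounded polyhedral set $\Omega\subset\R^n$, $n\ge2$. There are finitely many operators $A_j(t)$ and $B_j$ such that
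\begin{equation}\label{eq:factor}
e^{it\sqrt H}=\sum_jA_j(t)\,e^{it\sqrt{H_0}}\,B_j,\qquad t\in\R,
\end{equation}
and such that for every $1<p<\infty$,
\begin{enumerate}[i)]
\item $A_j(t):L^p(\R^n)\to L^p(\Omega)$ is bounded, and is smooth in $t$ in the operator norm,
\item $(1+H_0)^{s/2}B_j(1+H)^{-s/2}:L^p(\Omega)\to L^p(\R^n)$ is bounded for all $s\ge0$.
\end{enumerate}
\end{theorem}

We record four consequences. Here $\|f\|_{s,p}=\|(1+H)^{s/2}f\|_{L^p(\Omega)}$.

\begin{corollary}\label{cor}
Let $\Omega$ be as in Theorem~\ref{thm:bdd} and let $0<T<\infty$.
\begin{enumerate}[i)]
\item For $\lambda\ge1$ and $2\le q\le\infty$,
$$
\big\|\one_{[\lambda,\lambda+1]}(\sqrt H)\big\|_{L^2\to L^q}\les\lambda^{\max\{\frac{n-1}2-\frac nq,\ \frac{n-1}2(\frac12-\frac1q)\}}.
$$
\item If $2\le r\le\infty$, $2\le q<\infty$, $\frac2r+\frac{n-1}q\le\frac{n-1}2$ and $s=\frac n2-\frac nq-\frac1r$, then
$$\|e^{it\sqrt H}f\|_{L^r([0,T];L^q(\Omega))}\les\|f\|_{s,2}.$$
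\item If $1<p<\infty$ and $s=(n-1)|\frac12-\frac1p|$, then $\|e^{it\sqrt H}f\|_{p}\les\|f\|_{s,p}$ for $|t|\le T$.
\item Let $\frac{2(n+1)}{n-1}\le p<\infty$, or let $n=2$ and $4\le p<\infty$. If $s>\frac{n-1}2-\frac np$, then
$$\|e^{it\sqrt H}f\|_{L^p([0,T]\times\Omega)}\les\|f\|_{s,p}.$$
\end{enumerate}
\end{corollary}

On a cone we will see that $W_\pm W_\pm^*=I$ and $W_\pm^*W_\pm=\one_K(\pm D)$. The last operator is unbounded on $L^1$ when $K$ is not dense, so the endpoints $p=1,\infty$ cannot both be added to Theorem~\ref{thm:main}. For bounded Borel functions $F$ one has the intertwining identity
\begin{equation}\label{eq:inter}
F(H)=W_\pm F(H_0)W_\pm^*.
\end{equation}
By Theorem~\ref{thm:main}, every $L^p\to L^q$ bound for $F(H_0)$ with $1<p,q<\infty$ therefore holds for $F(H)$ on every polyhedral cone. This covers the Bochner--Riesz means and the uniform resolvent estimates. It also covers the Schr\"odinger groups of all orders $m\in\mathbb N$:
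$$
\|e^{-itH^m}\|_{L^{p'}(K)\to L^p(K)}\les|t|^{-\frac nm(\frac12-\frac1p)},\qquad 2\le p<\infty.
$$

Our starting point is the work of Erdo\u{g}an and Green \cite{EG1,EG2}, who proved the $L^p$ boundedness of the wave operators for $(-\Delta)^m+V$ when $n>2m$, extending the theorem of Yajima \cite{Yaj} for $m=1$. Later work treats rough potentials \cite{EGG}, threshold obstructions \cite{CMY,CSWY}, and long range potentials, for which the bounds fail \cite{HT}. Closest to our setting are the scale invariant potentials studied in \cite{MSZ,FSWZZ,DGZ}. In all of these papers the perturbation is of lower order and leaves the rays of the free equation unchanged. A wall does change the rays. However, the arguments of \cite{Yaj,EG1} write each Born term as an average of reflections, and Beceanu and Schlag \cite{BS} did the same for the full wave operator on $\R^3$. This suggests that flat mirrors should be allowed, and Theorem~\ref{thm:main} shows that they are. We know of no earlier $L^p$ bound, $p\ne2$, for wave operators in the presence of a boundary in dimension $n\ge2$, apart from the cases that are solved by the method of images.

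The exponent in Corollary~\ref{cor}~i) is the one found by Sogge \cite{Sog} for closed manifolds. Parts i) and ii) can fail on smooth strictly convex domains, see \cite{SmSo,Iva}. For polygons, part i) is due to Blair, Ford and Marzuola \cite{BFM2}, and Strichartz estimates were obtained in \cite{Ford,BFHM,BFM1}. Those papers rest on explicit formulas for two dimensional cones, which go back to Sommerfeld and to Cheeger and Taylor \cite{CT}. When $n\ge3$ the cross section of a cone has corners itself, and its eigenfunctions are not explicit. The propagation of singularities at corners is described in \cite{Vasy,MVW}. To our knowledge Corollary~\ref{cor} is new for general polyhedra in every dimension $n\geq3$.

There is no Born series for a wall, and we do not construct the diffracted waves. We instead compare two wave groups directly, through operators of the form $e^{is\nu}Be^{-is\nu'}$. Here $\nu$ and $\nu'$ are essentially the square roots of the Laplacians on two spaces, and $B$ is a cutoff to a region where the spaces agree. In dimensions greater than one each group is unbounded on $L^p$, but we show that the product is bounded. The Mellin transform relates these products on the \emph{link} $K\cap S^{n-1}$ to wave operators on the cone $K$, and the relation can be used in both directions. We can therefore pass from a link to its cone $L$, then to $L\times\R$, and then to the link of $L\times\R$. Every link is locally of this last form, which permits an induction on the dimension. The Mellin form of the Hankel transform is classical, and its use for wave operators on the half-line can be found in \cite{BDG}. We do not treat the infinite time wave operators for a bounded obstacle.

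In Section~\ref{sec:reg} we introduce the class of operators on which the induction runs. Section~\ref{sec:cone} relates a cone to its link, and Section~\ref{sec:link} contains the induction and the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:bdd} and Corollary~\ref{cor} are proved in Section~\ref{sec:bdd}, and Theorem~\ref{thm:curved} in Section~\ref{sec:curved}. The proofs of four technical lemmas are collected in Section~\ref{sec:tech}.

\section{Regular operators}\label{sec:reg}

Fix one of the two boundary conditions and let $n\ge2$. The letter $X$ denotes a space of one of two kinds, with which we associate a dimension $d$ and a number $c$.
\begin{itemize}
\item $X$ is the link of a polyhedral cone in $\R^n$. Then $d=n-1$ and $c=\frac{n-2}2$.
\item $X$ is a translated polyhedral cone or a bounded polyhedral set in $\R^n$. Then $d=n$ and $c=0$.
\end{itemize}
The empty set is allowed. Let $H_X\ge0$ be the Laplacian of $X$, and put
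$$
\nu=\nu_X=1+\sqrt{H_X+c^2}.
$$
On a link we have $\nu\ge n/2$. Primed objects refer to a second space $X'$ in the same sphere or Euclidean space. Distances are those of the ambient space. With $[F]_k=\max_{i\le k}\sup_{\lambda\geq 0}|\lambda^iF^{(i)}(\lambda)|$, we have the following standard facts.
\begin{enumerate}[(A)]
\item $\|e^{-tH_X}\|_{1\to\infty}\les t^{-d/2}$ for $0<t\le1$, and for all $t>0$ on a cone. In particular, if $X$ has finite measure then the spectrum is discrete, and the counting function and the suprema of the normalized eigenfunctions grow polynomially.
\item The wave $\cos(s\sqrt{H_X+c^2})u$ is supported within distance $|s|$ of $\supp u$. It is unchanged if $X$ is altered outside a neighborhood of that set.
\item $\|F(\sqrt{H_X})\|_{p\to p}+\|F(\nu)\|_{p\to p}\les[F]_{n+1}$ for $1<p<\infty$.
\end{enumerate}
Indeed, up to a null set $X$ is a finite union of convex polyhedra. The Nash inequality holds on each of them, hence on $X$, and this gives (A). Fact (B) follows from the energy inequality. Together they give Gaussian upper bounds for the heat kernel \cite{CS}, so that (C) follows from the multiplier theorem \cite[Theorem 3.1]{DOS}.

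A family $\mB$ of operators from $L^p(X')$ to $L^p(X)$ is \emph{R-bounded} if
$$
\Big\|\Big(\sum|B_iu_i|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum|u_i|^2\Big)^{1/2}\Big\|_p,\qquad B_i\in\mB.
$$
The least such $C$ is its R-bound. A single bounded operator is R-bounded, and so is a bounded family of multiplication operators. The property is preserved by sums, products and closed absolutely convex hulls. We use the theorem of Weis \cite{Weis} in the following form.
\begin{enumerate}
\item[(D)] Let $1<p<\infty$. If $M(\sigma):L^p(X')\to L^p(X)$ is $C^1$ for $\sigma\in\R\setminus\{0\}$ and the family $\{M(\sigma),\sigma M'(\sigma)\}$ is R-bounded, then $M$ is a Fourier multiplier from $L^p(\R;L^p(X'))$ to $L^p(\R;L^p(X))$. Its norm is at most a constant times the R-bound.
\end{enumerate}

Let $\mH^l(X)$, $l\in\R$, be the Hilbert scale with norms $\|\nu^lu\|_2$. An operator has \emph{order} $k$ if it maps $\mH^{l+k}(X')$ to $\mH^l(X)$ for all $l$. It is \emph{smoothing} if it has every order, in which case its kernel is bounded by (A). Write
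$$
\delta B=H_XB-BH_{X'},\qquad B(s)=e^{is\nu}Be^{-is\nu'}.
$$
Following the usage of \cite[Appendix B]{CM}, we call $B$ \emph{regular} if $\delta^kB$ has order $k$ for all $k\ge0$. We define $\mC(X',X)$ to be the set of regular operators $B$ such that
$$
\sup_{|s|\le T}\|B(s)\|_{L^p(X')\to L^p(X)}<\infty\qquad\text{for all }T<\infty\text{ and }1<p<\infty.
$$
Both the regular operators and the classes $\mC$ are closed under sums, products, adjoints and the maps $B\mapsto B(s)$. Also $I\in\mC(X,X)$.

For a function $m(a,b)$ we write $m\circ B$ for the double operator integral with respect to $\nu$ and $\nu'$, see \cite{BiSo}. It is determined by the rule $(F(a)G(b))\circ B=F(\nu)BG(\nu')$, and $(m_1m_2)\circ B=m_1\circ(m_2\circ B)$. On links it is the entrywise product of matrices in the eigenbases. On other spaces we only need $m\in C_c^\infty$, which we expand in a Fourier series.

Put $N=2n+5$. A \emph{$j$-symbol} is a function $m_0(2^{-j}a,2^{-j}b)$ with $\supp m_0\subset[\frac18,8]^2$ and $\|m_0\|_{C^N}\le1$. The next three lemmas are proved in Section~\ref{sec:tech}.

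\begin{lemma}\label{lem:LP}
Let $1<p<\infty$ and let $\mB$ be R-bounded. Consider the finite sums $\sum_jT_j$ in which each $T_j$ is an average of operators $m\circ B$, with $B\in\mB$ and $m$ a $j$-symbol. These sums form an R-bounded family, whose R-bound is at most a constant times that of $\mB$. Moreover, on a cone the family $\{F(\sqrt H):[F]_N\le1\}$ is R-bounded.
\end{lemma}

Fix $\beta\in C_c^\infty(\frac12,2)$ such that the functions $\beta_j=\beta(2^{-j}\cdot)$, $j\in\Z$, sum to one on $(0,\infty)$. Fix $j_0$ with $2^{j_0}\ge8n$. We call a pair $(j,k)$ \emph{central} if $j\ge j_0$ and $|j-k|\le2$, and we set
$$
\eta_j(a,b)=\beta_j(a)\sum_{|k-j|\le2}\beta_k(b).
$$

\begin{lemma}\label{lem:L2}
If $B$ is regular, then $B(s)$ is smooth in $s$ in the $L^2$ operator norm. For every $l$, and all $j,k\geq0$ such that $(j,k)$ is not central,
$$
\|\beta_j(\nu)B\beta_k(\nu')\|_{2\to2}\le C_l2^{-l\max(j,k)}.
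$$
\end{lemma}

The last lemma recovers $B(s)$ from its averages in $s$.

\begin{lemma}\label{lem:avg}
Let $B$ be regular and bounded on $L^p$, where $1<p<\infty$. Let $\mathcal I$ be a bounded open interval, and suppose that
\begin{equation}\label{eq:avg}
\sup_J\Big\|\sum_{j=j_0}^J\eta_j\circ\int_{\mathcal I}\psi(s)B(s)\,ds\Big\|_{p\to p}\les\|\psi\|_{C^N}
\end{equation}
for $\psi\in C_c^\infty(\mathcal I)$. Then for $q$ strictly between $2$ and $p$, the operator $B(s)$ is bounded on $L^q$ and is smooth in $s\in \mathcal I$ in that operator norm. If $B\in\mC(X',X)$, then the same holds for all $s\in\R$ and $1<q<\infty$.
\end{lemma}

\section{Cones: Passage to and from the link}\label{sec:cone}

Let $K\subset\R^n$, $n\ge2$, be a cone with link $Y$. In this section $\nu=\nu_Y$, and an operator on the link acts on functions on the cone through the angular variable. If $\nu\varphi=a\varphi$, define
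$$
\mF_K(h\varphi)(\rho\theta)=e^{-\frac{i\pi}2(a-\frac n2)}\varphi(\theta)\int_0^\infty(r\rho)^{1-\frac n2}J_{a-1}(r\rho)h(r)r^{n-1}\,dr.
$$
For $K=\R^n$ this is the unitary Fourier transform $\mF$. By separation of variables, see \cite{CT}, the operator $\mF_K$ is unitary and
\begin{equation}\label{eq:F}
\mF_KH\mF_K^*=|x|^2,\qquad\mF_K^2=e^{-i\pi(\nu-\frac n2)}.
\end{equation}
Weber's formula for the Gaussian integral of two Bessel functions gives
\begin{equation}\label{eq:weber}
e^{-itH}u(x)=(2it)^{-\frac n2}e^{\frac{i|x|^2}{4t}}\mF_K\big(e^{\frac{i|\cdot|^2}{4t}}u\big)\Big(\frac x{2t}\Big),\qquad t>0.
\end{equation}
In particular $\mF_{K\times\R}=\mF_K\otimes\mF_\R$. Given two cones and a bounded operator $B:L^2(Y')\to L^2(Y)$, put
$$
T_B=\mF_K^*B\mF_{K'}.
$$
By \eqref{eq:weber}, for bounded $f$ and $t>0$ we have
\begin{equation}\label{eq:schr}
e^{itH}f(|x|)Be^{-itH'}=e^{-\frac{i|x|^2}{4t}}f(2|t|\sqrt H)\,T_B\,e^{\frac{i|x|^2}{4t}}.
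\end{equation}
For $t<0$ the same formula holds with $\mF_KB\mF_{K'}^*=T_{B(-\pi)}$ in place of $T_B$. Taking $f=1$, $K'=\R^n$ and $B=\one_Y$, we see that the wave operators exist and that
\begin{equation}\label{eq:W}
W_+=\mF_K^*\one_K\mF,\qquad W_-u=\overline{W_+\overline u}.
\end{equation}
This proves \eqref{eq:inter} and the identities preceding it, and shows that it suffices to study $W_+$. The goal of this section is the following.

\begin{prop}\label{prop:transfer}
Let $B:L^2(Y')\to L^2(Y)$ be regular and let $1<p<\infty$.
\begin{enumerate}[i)]
\item If $B\in\mC(Y',Y)$, then $T_B$ is bounded from $L^p(K')$ to $L^p(K)$.
\item If $T_B$ is bounded from $L^p(K')$ to $L^p(K)$, then \eqref{eq:avg} holds with $\mathcal I=(0,\pi)$ for all $\psi\in C^\infty([0,\pi])$.
\end{enumerate}
\end{prop}

We identify $L^p(K)$ with $L^p(\R;L^p(Y))$ by the isometry $u\mapsto e^{n\ell/p}u(e^\ell\theta)$, where $\ell=\log r$. A \emph{test function} is a finite sum of products $h(\ell)\varphi(\theta)$ with $h\in C_c^\infty(\R)$ and $\varphi$ an eigenfunction. By (C), test functions are dense.

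\begin{lemma}\label{lem:mellin}
On test functions, $T_B$ is the Fourier multiplier in $\ell$ with symbol
$$
M(\sigma)=\big(\mu\,e^{i(a-b)\vartheta}\big)\circ B.
$$
Here $\mu$ and $\vartheta$ are smooth functions of $a,b\ge n/2$ and $\sigma\in\R$ with the following properties.
\begin{enumerate}[i)]
\item $0<\vartheta<\pi$. Also $\vartheta\to0$ as $\sigma\to+\infty$, and $\vartheta\to\pi$ as $\sigma\to-\infty$.
\item $|\mu|+|\sigma\partial_\sigma\mu|\les(a+b)^{n/2}$ and $|\sigma\partial_\sigma\vartheta|\les1$.
\item Let $j\ge j_0$ and $w_j(\sigma)=2^j/(4^j+\sigma^2)$. On $\supp\eta_j$, the derivatives of order $k\geq 0$ in $(a,b)$ of $\vartheta$, $\mu^{\pm1}$ and $\sigma\partial_\sigma\mu$ are $O(2^{-jk})$. Those of $\partial_\sigma\vartheta$ are $O(2^{-jk}w_j(\sigma))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\nu\varphi=a\varphi$ and $z\in i\R$, the Mellin transform of the Bessel function gives
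$$
\mF_K(r^{-\frac n2+z}\varphi)=e^{-\frac{i\pi}2(a-\frac n2)}\gamma(a,z)r^{-\frac n2-z}\varphi,\qquad\gamma(a,z)=2^z\frac{\Gamma(\frac{a+z}2)}{\Gamma(\frac{a-z}2)}.
$$
Hence $T_B$ acts on the Mellin component $r^{-n/2+z}$ by the matrix
\begin{equation}\label{eq:matrix}
\Big(e^{\frac{i\pi}2(a-b)}\frac{\gamma(b,z)}{\gamma(a,z)}\Big)\circ B.
\end{equation}
Since $a,b\ge n/2$, its entries are analytic for $|\Re z|<n/2$. The space $L^p$ corresponds to the line $z=\kappa+i\sigma$ with $\kappa=\frac n2-\frac np$, which lies in this strip. On that line \eqref{eq:matrix} equals $M(\sigma)$ if we set $\Psi=\Gamma'/\Gamma$ and
\begin{gather*}
\vartheta=\frac\pi2-\int_0^1\Im\Psi\Big(\frac{b+t(a-b)+i\sigma}2\Big)dt,\\
\mu=\frac{q(b,\sigma)}{q(a,\sigma)},\qquad q(a,\sigma)=\frac{\gamma(a,\kappa+i\sigma)}{\gamma(a,i\sigma)}.
\end{gather*}

We have $\Im\Psi(x+iy)=\sum_{k\ge0}y/((x+k)^2+y^2)$. For $x\ge\frac12$ this is at most $\frac\pi2\tanh(\pi|y|)$ in absolute value, and it tends to $\pm\frac\pi2$ as $y\to\pm\infty$. This proves i). Next,
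$$
\log q(a,\sigma)=\kappa\log2+\frac12\int_0^\kappa\Big[\Psi\Big(\frac{a+x+i\sigma}2\Big)+\Psi\Big(\frac{a-x-i\sigma}2\Big)\Big]dx.
$$
When $\Re\zeta$ is bounded below by a positive number,
$$
\Psi(\zeta)=\log\zeta+O(1),\qquad\Psi'(\zeta)=\zeta^{-1}+O(|\zeta|^{-2}),\qquad\Psi^{(k)}(\zeta)=O(|\zeta|^{-k}),\ k\geq1.
$$
Thus $\log q=\kappa\log(a+|\sigma|)+O(1)$, and the derivatives of order $k\ge1$ in $(a,\sigma)$ of $\log q$ and of $\Im\Psi(\frac{a+i\sigma}2)$ are $O((a+|\sigma|)^{-k})$. In addition,
$$
\partial_\sigma\Im\Psi\Big(\frac{a+i\sigma}2\Big)=\frac12\Re\Psi'\Big(\frac{a+i\sigma}2\Big)=O\Big(\frac a{a^2+\sigma^2}\Big).
$$
These bounds give ii) and iii).

Finally, if $\varphi$ is an eigenfunction on $Y'$, then $B\varphi$ has rapidly decreasing coefficients. By (A) and ii), applying \eqref{eq:matrix} to $\varphi$ gives an analytic function of $z$ with values in $L^\infty(Y)$ that is bounded on closed substrips. For test functions we may therefore move the contour from $\Re z=0$ to $\Re z=\kappa$.
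\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
i) We first consider $(1-\sum_{j\ge j_0}\eta_j)\circ M(\sigma)$. By Lemma~\ref{lem:L2} and Lemma~\ref{lem:mellin}~ii), the entries of this matrix decrease rapidly in $a+b$, uniformly in $\sigma$. The same is true after applying $\sigma\partial_\sigma$. By (A) the corresponding kernels are uniformly bounded. Since links have finite measure, these operators form an R-bounded family, and (D) applies.

For the rest of $M(\sigma)$, multiply $B(s)$ by a cutoff that equals one on $[0,\pi]$ and take the Fourier transform. By Lemma~\ref{lem:avg},
$$
B(s)=\int e^{i\lambda s}B_\lambda\,d\lambda,\qquad0\le s\le\pi,
$$
where $\|B_\lambda\|_{p\to p}$ decreases rapidly. In the $(a,b)$ entry of this identity we may take $s=\vartheta(a,b,\sigma)$. This gives
$$
\sum_{j=j_0}^J\eta_j\circ M(\sigma)=\int\sum_{j=j_0}^J\big(\eta_j\,\mu\,e^{i\lambda\vartheta}\big)\circ B_\lambda\,d\lambda.
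$$
By Lemma~\ref{lem:mellin}~iii), both $\eta_j\mu e^{i\lambda\vartheta}$ and its image under $\sigma\partial_\sigma$ are $O(\la\lambda\ra^{N+1})$ multiples of $j$-symbols. Apply Lemma~\ref{lem:LP} with $\mB=\{B_\lambda\}$ and integrate in $\lambda$. We find that the hypothesis of (D) holds uniformly in $J$. Only finitely many $j$ act on a given test function, so i) follows.

ii) We first show that $\{M(\sigma)\}$ is R-bounded, by the argument of \cite{CP}. Take finitely many $\sigma_i\in\R$, finite sums of eigenfunctions $\varphi_i$, and $0\ne h\in C_c^\infty(\R)$. Put $v_i=e^{i\sigma_i\ell}h(\epsilon\ell)\varphi_i$. By Lemma~\ref{lem:mellin}, for each $\ell$,
$$
e^{-i\sigma_i\ell/\epsilon}(T_Bv_i)(\ell/\epsilon)\to h(\ell)M(\sigma_i)\varphi_i\quad\text{in }L^p(Y)\text{ as }\epsilon\to0.
$$
Apply the $\ell^2$-valued extension of $T_B$ to $(v_i)$, rescale $\ell$, and use Fatou's lemma. We obtain $\|(\sum|M(\sigma_i)\varphi_i|^2)^{1/2}\|_p\les\|(\sum|\varphi_i|^2)^{1/2}\|_p$, as claimed.

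Now substitute $s=\vartheta(a,b,\sigma)$ in each matrix entry of $\int_0^\pi\psi(s)B(s)\,ds$. By Lemma~\ref{lem:mellin}~i),
$$
\eta_j\circ\int_0^\pi\psi(s)B(s)\,ds=-\int_\R\big(\eta_j\,\psi(\vartheta)\,\mu^{-1}\partial_\sigma\vartheta\big)\circ M(\sigma)\,d\sigma.
$$
The function in parentheses is an $O(\|\psi\|_{C^N}w_j(\sigma))$ multiple of a $j$-symbol, and $\int w_j\,d\sigma=\pi$. Lemma~\ref{lem:LP} gives \eqref{eq:avg}.
\end{proof}

\section{Links: Induction on the dimension}\label{sec:link}

We begin with the local geometry. Near any point $y\in\R^n$, a polyhedral set $X$ coincides with a unique translated polyhedral cone $X_y$ with vertex $y$. If $K$ is a polyhedral cone and $y\ne0$, then $K_y$ is invariant under translations along $y$. After a rotation, $K_y=L\times\R$ for a polyhedral cone $L\subset\R^{n-1}$. If $X$ is the link of $K$ and $y\in S^{n-1}$, we let $X_y$ be the link of $K_y$.

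In both cases we fix an open ball $U_y$ about $y$, of radius less than one, on which $X$ and $X_y$ coincide. For $v\in U_y$ we have $(X_y)_v=X_v$. A \emph{bump at $y$} is a smooth real function of the distance to $y$ that equals one near $y$ and is supported in $U_y$. If $X$ and $X'$ coincide near the support of a function, we regard multiplication by it as an operator from $L^2(X')$ to $L^2(X)$. The main result of this section is the following.

\begin{prop}\label{prop:link}
Let $X\subset S^{n-1}$, $n\ge2$, be the link of a polyhedral cone. For each $y\in S^{n-1}$, every bump at $y$ belongs to $\mC(X_y,X)$.
\end{prop}

Let $d\ge2$, and let $(r,\theta)$, $\theta\in S^{d-1}$, be polar coordinates about $y$. Apart from the poles, $X_y$ is the set $\Sigma Z=\{\theta\in Z\}$ for a link $Z\subset S^{d-1}$. On this set
\begin{equation}\label{eq:polar}
H_{\Sigma Z}=H_r+w^{-2}H_Z,\qquad H_r=-\partial_r^2-(d-1)\frac{w'}w\partial_r.
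\end{equation}
Here $w=\sin r$ and $0<r<\pi$ in the spherical case, while $w=r$ and $0<r<\infty$ in the Euclidean case. The next lemma is proved in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:cutoff}
Suppose that either
\begin{enumerate}[a)]
\item $B:L^2(Z')\to L^2(Z)$ is regular, and $f(r)$ is smooth with compact support away from the poles, or
\item $Z=Z'$, $B=I$, and $f$ is a bump at $y$.
\end{enumerate}
Then $fB$ is regular from $\Sigma Z'$ to $\Sigma Z$. A bump at $y$ is also regular from $X_y$ to $X$.
\end{lemma}

The following lemma is the step that raises the dimension.

\begin{lemma}\label{lem:susp}
In the spherical case, let $f$ and $B$ be as in Lemma~\ref{lem:cutoff}, with $B\in\mC(Z',Z)$. Then $fB\in\mC(\Sigma Z',\Sigma Z)$.
\end{lemma}

\begin{proof}
Let $L,L'\subset\R^d$ be the cones over $Z,Z'$. Then $\Sigma Z$ is the link of $L\times\R$, whose points we write as $(x,z)$. On this cone $fB$ acts as $F(|x|,z)(B\otimes I)$, where $F$ is homogeneous of degree zero and smooth away from the origin. Since $\mF_{L\times\R}=\mF_L\otimes\mF_\R$,
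$$
T_{fB}=F(\sqrt{H_L},D_z)\,(T_B\otimes I).
$$
The second factor is bounded on $L^p$, $1<p<\infty$, by Proposition~\ref{prop:transfer}~i). The quantities $[F(\cdot,\zeta)]_N$ and $[\zeta\partial_\zeta F(\cdot,\zeta)]_N$ are bounded uniformly in $\zeta\ne0$. Hence the first factor is bounded on $L^p$ by Lemma~\ref{lem:LP} and (D).

By \eqref{eq:F} and the same tensor product formula, $e^{i\pi\nu_{\Sigma Z}}$ is a fixed scalar multiple of $e^{i\pi\nu_Z}$ composed with the reflection $z\mapsto-z$. Therefore
$$
(fB)(k\pi)=f_k\,B(k\pi),\qquad k\in\Z,
$$
where $f_k(r)$ is $f(r)$ or $f(\pi-r)$, and $B(k\pi)$ is computed on the links $Z,Z'$. As $B(k\pi)\in\mC(Z',Z)$, the first paragraph shows that $T_{(fB)(k\pi)}$ is bounded on $L^p$ for every $k$.

Apply Proposition~\ref{prop:transfer}~ii) to each $(fB)(k\pi)$ and add the results. This gives \eqref{eq:avg} for $fB$ on every bounded interval and for every $1<p<\infty$. Lemma~\ref{lem:avg} completes the proof.
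\end{proof}

We now assemble the local models. The argument is the same in the two geometries.

\begin{lemma}\label{lem:glue}
Let $X$ be a link or a bounded polyhedral set, of dimension $d\ge2$. Assume that Proposition~\ref{prop:link} holds for links in $S^{d-1}$, and that the conclusion of Lemma~\ref{lem:susp} holds in the ambient space of $X$. Then every bump at any point $y$ belongs to $\mC(X_y,X)$.
\end{lemma}

\begin{proof}
By case b) of Lemma~\ref{lem:susp}, every bump at $y$ lies in $\mC(X_y,X_y)$. We claim that for $v\in U_y$,
\begin{equation}\label{eq:small}
\text{every bump at $v$ with sufficiently small support lies in }\mC(X_v,X_y).
\end{equation}
We may assume that $v\ne y$. Write $X_y=\Sigma Z$, and let $\theta$ be the angular coordinate of $v$. In the same coordinates $X_v=\Sigma Z_\theta$. A bump $\chi$ at $\theta$ lies in $\mC(Z_\theta,Z)$ by hypothesis. For a suitable $f$, the function $f\chi$ equals one near $v$ and lies in $\mC(X_v,X_y)$. Composing it with a small bump at $v$ proves \eqref{eq:small}.

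Choose points $y_1=y,y_2,\dots,y_J$ and bumps $g_j$ at $y_j$ so that $g_1$ is the given bump and the sets $\{g_j=1\}$ cover $X$. Write $X_j=X_{y_j}$ and put
\begin{equation}\label{eq:partition}
\phi_j=g_j\prod_{i<j}(1-g_i),\qquad\text{so that }\sum_j\phi_j=1\text{ on }X.
\end{equation}
Choose $\epsilon>0$ and bumps $G_j$ at $y_j$ that equal one within distance $3\epsilon$ of $\supp g_j$. We next show that
\begin{equation}\label{eq:transition}
\phi:=\phi_jG_k\in\mC(X_k,X_j).
\end{equation}

Fix $v\in\supp\phi$, so that $v\in U_{y_j}\cap U_{y_k}$. Let $h$ and $\widetilde h$ be small bumps at $v$ with $\widetilde hh=h$. If $g$ is $g_i$ or $G_i$, then $gh\in\mC(X_v,X_v)$. Indeed, $gh=0$ when $v\notin\supp g$. Otherwise $gh=\widetilde h\,g\,h$ factors through $X_i$, and we use \eqref{eq:small} and its adjoint. Since $\phi$ is a polynomial in the $g_i$ and $G_i$, it follows that $\phi h\in\mC(X_v,X_v)$ for small $h$. Using \eqref{eq:small} again, we get $\phi h\in\mC(X_k,X_j)$ and $h\in\mC(X_k,X_k)$. By compactness there are finitely many such bumps $h_i$ with $\prod(1-h_i)=0$ on $\supp\phi$. Then $\phi=\sum_i(\phi h_i)\prod_{l<i}(1-h_l)$, which proves \eqref{eq:transition}.

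Now let $|s|\le\epsilon$. For $|t|>\epsilon$, the Fourier transform of $\lambda\mapsto e^{is|\lambda|}$ is a constant multiple of $s/(t^2-s^2)$. Hence $e^{is|\lambda|}$ is the sum of a rapidly decreasing function and an even function whose Fourier transform is supported in $(-3\epsilon,3\epsilon)$. By (B) and Lemma~\ref{lem:cutoff},
$$
e^{is\nu}\phi_j-G_je^{is\nu_j}\phi_j
$$
is smoothing on $X$, uniformly in $s$. Here $\nu_j=\nu_{X_j}$. Let $\widetilde X$ be the disjoint union of the $X_j$, with operator $\widetilde\nu$. Define $\Phi u=(\phi_ju)_j$ and $G(u_j)_j=\sum_jG_ju_j$. Then $e^{is\nu}=Ge^{is\widetilde\nu}\Phi$ modulo smoothing operators, and $P=\Phi G$ lies in $\mC(\widetilde X,\widetilde X)$ by \eqref{eq:transition}. Taking the $k$th power, we find that
$$
e^{iks\nu}Ge^{-iks\widetilde\nu}=G\,P(s)P(2s)\cdots P(ks)+SGe^{-iks\widetilde\nu},
$$
where $S$ is smoothing on $X$. The first term is bounded on $L^p$ for $1<p<\infty$. For large $l$, write the second as
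$$
\big[SG(1+H_{\widetilde X})^l\big]\big[(1+H_{\widetilde X})^{-l}e^{-iks\widetilde\nu}\big].
$$
The left factor has a bounded kernel with bounded support, and the right factor is bounded on $L^p$ by (C). These bounds are uniform for $|s|\le\epsilon$, and $k$ is arbitrary. Thus $G_1\in\mC(X_y,X)$, and the same follows for $g_1=G_1g_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
When $n=2$, a link is the circle or a finite union of arcs, and $c=0$. By odd or even periodic extension and the theorem of M.~Riesz on conjugate functions, $e^{is\nu}$ is itself uniformly bounded on $L^p$, $1<p<\infty$. A bump is constant near the endpoints of the arcs, so it is regular. This proves the claim for $n=2$. Lemmas~\ref{lem:susp} and~\ref{lem:glue} give the inductive step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $n$, and write $W_K$ for the operator $W_+$ of the cone $K$. For $K=(0,\infty)$, the method of images gives $W_Ku(x)=u_+(x)\mp u_+(-x)$, where $u_+=\one_{(0,\infty)}(D)u$ and the sign depends on the boundary condition. This is bounded on $L^p$ for $1<p<\infty$. The other cones in $\R$ are trivial or reduce to this one.

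Let $n\ge2$ and form the partition \eqref{eq:partition} on the link $Y$. Put $K_j=K_{y_j}$, with link $Y_j$. By Proposition~\ref{prop:link}, $g_i\in\mC(Y_i,Y)$ and $g_i=g_iG_i\in\mC(Y,Y)$. Hence $\phi_j\in\mC(Y_j,Y)$. Since $\one_K=\sum_j\phi_j\one_{K_j}$, formula \eqref{eq:W} gives
$$
W_K=\sum_jT_{\phi_j}W_{K_j}.
$$
Each $T_{\phi_j}$ is bounded on $L^p$ by Proposition~\ref{prop:transfer}~i). After a rotation $K_j=L_j\times\R$, and $W_{K_j}=W_{L_j}\otimes I$ is bounded by the inductive hypothesis.
\end{proof}

\section{Bounded polyhedra}\label{sec:bdd}

To apply Lemma~\ref{lem:glue} to a bounded polyhedron we need the Euclidean version of Lemma~\ref{lem:susp}. In this section $\nu=1+\sqrt H$.

\begin{lemma}\label{lem:euclid}
In the Euclidean case, let $f$ and $B$ be as in Lemma~\ref{lem:cutoff}, with $B\in\mC(Z',Z)$. Then $fB\in\mC(\Sigma Z',\Sigma Z)$.
\end{lemma}

\begin{proof}
Let $E(t)=e^{itH}fBe^{-itH'}$. By \eqref{eq:schr}, Proposition~\ref{prop:transfer}~i) and Lemma~\ref{lem:LP}, the family $\{E(t):t\ne0\}$ is R-bounded on $L^p$ for $1<p<\infty$. Put $\rho=a+b-2$, so that $(a-1)^2-(b-1)^2=\rho(a-b)$. For $j\ge j_0$, the number $\rho$ is comparable to $2^j$ on $\supp\eta_j$. The substitution $s=t\rho$ gives
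$$
\eta_j\circ\int\psi(s)(fB)(s)\,ds=\int\big(\eta_j\,\rho\,\psi(t\rho)\big)\circ E(t)\,dt.
$$
Let $\psi$ be supported in a fixed bounded interval. Then the function in parentheses vanishes unless $|t|\les2^{-j}$, and it is an $O(2^j\|\psi\|_{C^N})$ multiple of a $j$-symbol. Lemma~\ref{lem:LP} gives \eqref{eq:avg}, and Lemma~\ref{lem:avg} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bdd}]
By Proposition~\ref{prop:link} and Lemma~\ref{lem:euclid}, we may apply Lemma~\ref{lem:glue} to $X=\Omega$. In the notation of its proof, $G_j\in\mC(X_j,\Omega)$ and $\phi_j\in\mC(\Omega,X_j)$. Let $W_j$ be the wave operator $W_+$ of the translated cone $X_j$. Since $\sum G_j\phi_j=I$, identity \eqref{eq:inter} gives
$$
e^{it\sqrt H}=\sum_jG_j(t)e^{it\sqrt{H_{X_j}}}\phi_j=\sum_j\big[G_j(t)W_j\big]e^{it\sqrt{H_0}}\big[W_j^*\phi_j\big].
$$
This is \eqref{eq:factor}. Part i) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:avg}.

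By (C) and the intertwining property of $W_j$, part ii) reduces to the boundedness of $\nu_j^s\phi_j\nu^{-s}$. Write $\ad B=\nu_jB-B\nu$. Up to constant factors, the operators $\ad^l\phi_j$ are the derivatives of $\phi_j(t)$ at $t=0$, so they are bounded on $L^p$. For integers $k\ge0$,
$$
\nu_j^k\phi_j\nu^{-k}=\sum_{l=0}^k\binom kl(\ad^l\phi_j)\nu^{-l}
$$
is therefore bounded. The imaginary powers of $\nu$ and $\nu_j$ have polynomially growing norms by (C), so complex interpolation gives all $s\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:bdd}, parts ii)--iv) follow from the same estimates on $\R^n$. These are proved in \cite{KT} for ii), in \cite{Miy,Per} for iii), and in \cite{BD,GWZ} for iv).

For i), take a Schwartz function $\rho$ with $|\rho|\ge1$ on $[0,1]$ and with $\widehat\rho$ compactly supported. On $\supp\widehat\rho$ we may write $A_j(t)=\int e^{it\alpha}A_{j,\alpha}\,d\alpha$, where $\|A_{j,\alpha}\|_{q\to q}$ decreases rapidly for $1<q<\infty$. Then
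$$
\rho(\sqrt H-\lambda)=\sum_j\int A_{j,\alpha}\,\rho(\sqrt{H_0}-\lambda+\alpha)B_j\,d\alpha.
$$
For $\frac{2(n+1)}{n-1}\le q<\infty$, the Stein--Tomas theorem gives $\|\rho(\sqrt{H_0}-\tau)\|_{2\to q}\les\la\tau\ra^{\frac{n-1}2-\frac nq}$. This proves i) for these $q$. Smaller $q$ follow by interpolation with $L^2$. The case $q=\infty$ follows from the bound $\|e^{-H/\lambda^2}\|_{q\to\infty}\les\lambda^{n/q}$, which is a consequence of (A).
\end{proof}

\section{Curved boundaries}\label{sec:curved}

We now use the second half of Proposition~\ref{prop:transfer} to show that flatness is necessary. The last step is the usual test for the sharpness of $L^p$ bounds on Fourier integral operators, see \cite{SSS}.

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
With the Dirichlet condition, (A)--(C) hold on every open subset $Y$ of the sphere, because the heat kernel is dominated by that of the sphere. Lemmas~\ref{lem:LP}--\ref{lem:avg} and Section~\ref{sec:cone} use nothing else about the link.

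Suppose that $W_+$ is bounded on $L^p$ for some $p\ne2$. By interpolation we may assume that $1<p<\infty$. Any $\chi\in C_c^\infty(Y)$ is regular from $S^{n-1}$ to $Y$, by interior elliptic regularity. Moreover $T_\chi=W_+\chi(D/|D|)$ is bounded on $L^p$. By Proposition~\ref{prop:transfer}~ii) and Lemma~\ref{lem:avg}, there is $q\ne2$ in $(1,\infty)$ such that
\begin{equation}\label{eq:contra}
\chi(s)=e^{is\nu_Y}\chi e^{-is\nu_{S^{n-1}}}\quad\text{is bounded on $L^q$ for }0<s<\pi.
\end{equation}

By assumption, $\partial Y$ has a smooth point at which some principal curvature $k$ is not zero. Let $x(t)$ be the unit speed great circle that enters $Y$ normally through this point at $t=0$. Fix a small $\epsilon>0$. Choose $\chi,\chi_1\in C_c^\infty(Y)$ with small supports, equal to one near $x(\epsilon)$ and near $x(2\epsilon)$ respectively. Let $Q$ be a pseudodifferential cutoff of order zero to a small conic neighborhood of the covector $\dot x(-2\epsilon)$, and put
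$$
E=\chi_1\,\chi(3\epsilon)\,Q.
$$
The free group carries this covector to $x(\epsilon)$. The group of $Y$ then runs it backwards into the wall, where it is reflected, and it ends at $x(2\epsilon)$. By (B), modulo smoothing operators only the smooth part of the wall is involved. By the parametrix for transversal reflection \cite[Chapter IX]{Tay}, $E$ is a Fourier integral operator of order zero. It is elliptic at the given covector, and is associated with the canonical transformation just described.

This transformation does not map the tangent space of the cotangent fiber at $x(-2\epsilon)$ to that of the fiber at $x(2\epsilon)$. To see this, take the Jacobi field $\sin(t+2\epsilon)$ in the principal direction. At distance $\tau$ from the wall, the reflected field is
$$
\sin(2\epsilon-\tau)\pm2k\sin(2\epsilon)\sin\tau,
$$
with the sign depending on the orientation. It does not vanish at $\tau=2\epsilon$. The inverse transformation has the same property. Replacing $E$ by $E^*$ if necessary, we may therefore assume that $q<2$.

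In suitable local coordinates on $\R^d$, $d=n-1$, we have modulo a smoothing operator
$$
Eu(x)=\int e^{iS(x,\xi)}e(x,\xi)\widehat u(\xi)\,d\xi,
$$
where $S$ is homogeneous of degree one in $\xi$ and $e$ is a symbol of order zero. Let $(0,\xi_0)$ be the initial covector and let $x_0$ be the base point of its image. The preceding paragraph says that $S_{\xi\xi}(x_0,\xi_0)\ne0$. Take $\widehat{u_h}(\xi)=\varphi(h\xi)$, where $\varphi\neq0$ is smooth and supported near $\xi_0$. As $h\to0$, ellipticity and van der Corput's lemma in one variable give
$$
\|Eu_h\|_2^2\gtrsim h^{-d},\qquad\|Eu_h\|_\infty\les h^{-d+\frac12}.
$$
Since $\|u_h\|_q^q$ is comparable to $h^{d-qd}$, we obtain
$$
\|Eu_h\|_q^q\ge\frac{\|Eu_h\|_2^2}{\|Eu_h\|_\infty^{2-q}}\gtrsim h^{-\frac{2-q}2}\|u_h\|_q^q.
$$
This contradicts \eqref{eq:contra}.
\end{proof}

\section{Multiplier estimates and proofs of the lemmas}\label{sec:tech}

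\begin{proof}[Proof of Lemma~\ref{lem:LP}]
Take $\widetilde\beta\in C_c^\infty(\frac1{16},16)$ equal to one on $[\frac18,8]$, and put $e_k(a)=\widetilde\beta(a)e^{ika/4}$. By Fourier series, a $j$-symbol equals
$$
\sum_{l\in\Z^2}c_l\,e_{l_1}(2^{-j}a)e_{l_2}(2^{-j}b),\qquad|c_l|\les\la l\ra^{-N}.
$$
Each of the sums in question therefore has the form
$$
T=C\sum_l\la l\ra^{-N}\sum_je_{l_1}(2^{-j}\nu)B_{j,l}\,e_{l_2}(2^{-j}\nu'),
$$
with $B_{j,l}$ in the closed absolutely convex hull of $\mB$. Applying (C) to $\sum_j\pm e_k(2^{-j}\cdot)$ and using Khintchine's inequality, we get
$$
\Big\|\Big(\sum_{i,j}|e_k(2^{-j}\nu)u_i|^2\Big)^{1/2}\Big\|_p\les\la k\ra^{n+1}\Big\|\Big(\sum_i|u_i|^2\Big)^{1/2}\Big\|_p,\qquad1<p<\infty.
$$
Given such sums $T^i$, we estimate $\sum_i\la T^iu_i,v_i\ra$ for fixed $l$ as follows. Move $e_{l_1}(2^{-j}\nu)$ onto $v_i$, and apply the Cauchy--Schwarz inequality in $(i,j)$ and then H\"older's inequality. Remove the $B_{j,l}$ by R-boundedness, and use the last display with exponents $p$ and $p'$. The resulting series $\sum_l\la l\ra^{2n+2-N}$ converges.

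On a cone the operator $\sqrt H$ is injective, and the same proof applies to it with $j\in\Z$. Taking $\mB=\{I\}$ and the symbols $F(a)\eta_j(a,b)$ gives the last statement.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:L2}]
Put $\omega=\nu-1$ and $\ad B=\omega B-B\omega'$, so that $\delta B=\omega^2B-B\omega'^2$. For the first claim it suffices to show that $\ad^kB$ is bounded on $L^2$ for all $k\ge1$. This is clear for smoothing operators. Since $B$ has order zero, composing it on either side with the spectral projection onto $[0,1]$ gives a smoothing operator. We may thus assume that $\omega,\omega'\ge1$.

By regularity, $\delta^kB=\omega^{k/2}T\omega'^{k/2}$ with $T$ bounded. The identity $(a-b)^k=(a^2-b^2)^k(a+b)^{-k}$ gives
$$
\la(\ad^kB)u,v\ra=\frac1{(k-1)!}\int_0^\infty\big\la T(t\omega')^{\frac k2}e^{-t\omega'}u,\,(t\omega)^{\frac k2}e^{-t\omega}v\big\ra\frac{dt}t.
$$
This is $O(\|u\|_2\|v\|_2)$ by the Cauchy--Schwarz inequality and the spectral theorem.

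For the second claim we may discard finitely many pairs and assume that $|j-k|\ge3$. The Fourier transform of $(a-b)^{-l}\beta_j(a)\beta_k(b)$ then has $L^1$ norm $O(2^{-l\max(j,k)})$, as one sees by rescaling $a$ and $b$ separately. Applying this symbol to the bounded operator $\ad^lB$ gives the estimate.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
Fix $q_1$ strictly between $q$ and $p$. For $s\in\mathcal I$, fact (C) shows that $\beta_j(\nu)B(s)\beta_k(\nu')$ has norm $O(2^{C\max(j,k)})$ on $L^p$. By interpolation with Lemma~\ref{lem:L2}, the sum over the pairs that are not central converges absolutely on $L^{q_1}$. After integration against $\psi$, the sum over the central pairs is bounded on $L^2$ by almost orthogonality, and on $L^p$ by \eqref{eq:avg}. Hence
$$
\Big\|\int\psi(s)B(s)\,ds\Big\|_{q_1\to q_1}\les\|\psi\|_{C^N}.
$$
If $B\in\mC(X',X)$, this bound is immediate for every $1<q_1<\infty$ and every bounded $\mathcal I$.

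Now fix $\psi$ and put $B_\lambda=\int\psi(s)e^{-i\lambda s}B(s)\,ds$. Its norm on $L^{q_1}$ is $O(\la\lambda\ra^N)$, and its norm on $L^2$ decreases rapidly by Lemma~\ref{lem:L2}. By interpolation its norm on $L^q$ decreases rapidly. Fourier inversion shows that $\psi(s)B(s)$ is smooth in that norm.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
Below, $g(r)$ denotes a smooth function with compact support away from the poles. By a \emph{term of weight $k$} we mean an operator $g\,\partial_r^iA$, where $0\le i\le k$ and $A$ acts from $Z'$ to $Z$, with $\delta^lA$ of order $k-i+l$ for all $l\geq 0$. By \eqref{eq:polar},
$$
\delta(g\partial_r^iA)=[H_r,g\partial_r^i]A+w^{-2}g\partial_r^i\,\delta A+[w^{-2},g\partial_r^i]AH_{Z'}.
$$
So $\delta$ maps a term of weight $k$ to a finite sum of terms of weight $k+1$.

Expanding in eigenfunctions of $H_Z$ turns \eqref{eq:polar} into the ordinary differential operators $H_r+w^{-2}\lambda^2$. Away from the poles these are elliptic with parameter $\lambda$. Their interior estimates show that for integers $l\ge0$,
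$$
\|gu\|_{\mH^l}\les\sum_{i\le l}\|\partial_r^i\nu_Z^{l-i}(gu)\|_2\les\|u\|_{\mH^l}.
$$
Hence a term of weight $k$ maps $\mH^{l+k}$ to $\mH^l$. Its adjoint is a sum of terms of the same weight, so by duality and interpolation it has order $k$. In case a), $fB$ is a term of weight zero, and we are done.

In case b), $f$ is constant near the poles, and $\delta f=(H_rf)-2f'\partial_r$ is a sum of terms of weight one. Thus $\delta^kf$ has order $k$ for $k\ge1$. The identity $H^kf=\sum_i\binom ki(\delta^if)H^{k-i}$, with duality and interpolation, shows that $f$ has order zero. This argument only involves the part of the space near $\supp f$, where $X$ and $X_y$ coincide. It therefore also applies to $f$ as an operator from $X_y$ to $X$.
\end{proof}

\end{document}
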